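\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{Rainbow Triangles, Maximum Cuts, and Extremal Blow-Ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that blow-ups of Cayley graphs are extremal for two problems that originate with Erd\H{o}s. For $q\ge 17$, we prove that asymptotically at most a $(q-1)(q-2)/(q^2-2q+2)$ fraction of the triangles in a $q$-edge-colored complete graph are rainbow, and that this value is attained if and only if there is a projective plane of order $q-1$. This solves the $q$-color version of a problem of Erd\H{o}s and S\'os for infinitely many $q$. The extremal construction is an iterated blow-up of a Cayley coloring, and it is matched by a sum of squares that can be checked by hand. We also prove, for all sufficiently large $r$, Sudakov's conjecture that the Tur\'an graph is the $K_{r+1}$-free graph furthest from being bipartite. This follows from an improvement of F\"uredi's stability theorem by a factor independent of $r$.
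\end{abstract}

\section{Introduction}

Many exact results in Extremal Combinatorics pair a finite construction with a certificate from Razborov's flag algebras~\cite{Razborov}. Parczyk, Pokutta, Spiegel, and Szab\'o~\cite{PPSS} made this pairing systematic for Ramsey multiplicity problems; see~\cite{EF} for later progress. They look for the optimum among blow-ups of Cayley graphs and match it with a sum of squares. Stability then follows because the neighborhoods in a few labelled vertices identify the parts of the blow-up. These computations treat one small instance at a time. Here we work, without a computer, on problems with an unbounded parameter. For our first problem we use all three steps of their plan. For the second the construction is evident, and the work lies in a stability bound that is uniform in the parameter.

\subsection{The rainbow triangle problem}

A triangle in an edge-colored graph is \emph{rainbow} if its edges have three different colors. Let $F_q(n)$ be the maximum number of rainbow triangles in a coloring of $E(K_n)$ with $q$ colors. By averaging, $F_q(n)/\binom n3$ is non-increasing, so we may define
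\[
\rho_q=\lim_{n\to\infty}F_q(n)\Big/\binom n3 .
\]
Erd\H{o}s and S\'os asked for $F_3(n)$ and proposed an iterated blow-up of the properly colored $K_4$ as the answer, see~\cite{EH}. More than forty years later, Balogh, Hu, Lidick\'y, Pfender, Volec, and Young~\cite{BHLPVY} confirmed this for large $n$ with flag algebras, showing that $\rho_3=2/5$. De Silva et al.~\cite{DeSilva} studied such constants for arbitrary graphs and numbers of colors under the name \emph{anti-Ramsey multiplicities}. Bates et al.~\cite{Bates} showed that $\rho_q$ exceeds the random value $(q-1)(q-2)/q^2$ for every $q\ge3$. To our knowledge, $\rho_q$ was not known for any $q\ge4$. Write
\[
\rho_q^*=\frac{(q-1)(q-2)}{(q-1)^2+1}.
\]

\begin{theorem}\label{thm:rainbow}
Let $q\ge17$. Then $F_q(n)\le\rho_q^*(n^3-n)/6$ for every $n$. If there is a projective plane of order $q-1$, then equality holds whenever $n$ is a power of $(q-1)^2$, and $\rho_q=\rho_q^*$. If there is none, then $\rho_q<\rho_q^*$.
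\end{theorem}

This determines $\rho_q$ whenever $q-1\ge16$ is a prime power; for instance, $\rho_{17}=240/257$. As $\rho_q$ is non-decreasing in $q$, it also gives $1-\rho_q=(1+o(1))/q$ for all large $q$, a third of the random value. The last assertion shows that determining every $\rho_q$ would decide for which orders $m\ge16$ projective planes exist.

\subsection{Making graphs with bounded clique number bipartite}

Let $D_k(G)$ be the least number of edges whose deletion makes $G$ $k$-partite. Erd\H{o}s conjectured that an $n$-vertex graph satisfies $D_2(G)\le n^2/25$ if it is triangle-free and $D_2(G)\le(1+o(1))n^2/9$ if it is $K_4$-free. Sudakov~\cite{Sudakov} proved the second statement and conjectured that for every $r\ge3$ the balanced complete $r$-partite graph maximizes $D_2$ among $K_{r+1}$-free graphs. Hu, Lidick\'y, Martins, Norin, and Volec~\cite{HLMNV} settled the case $r=5$. We prove the conjecture for all but finitely many $r$.

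\begin{theorem}\label{thm:cut}
Let $r\ge10^{10}$. Every $K_{r+1}$-free graph $G$ on $n$ vertices satisfies
\[
D_2(G)\le\left\lfloor\frac{(r-1)^2}{4}\right\rfloor\frac{n^2}{r^2},
\]
with equality if and only if $G$ is complete $r$-partite with parts of equal size.
\end{theorem}

Let $t(G)=\frac{r-1}{2r}n^2-e(G)$, which is non-negative for $K_{r+1}$-free $G$ by Tur\'an's theorem. F\"uredi~\cite{Furedi} proved that $D_r(G)\le t(G)$. This is a linear bound of the kind called \emph{perfect stability} in~\cite{PST,PPSS}. Much sharper estimates hold when $t(G)/n^2$ is small in terms of $r$~\cite{BCLLP,KRS}. The idea of approaching Sudakov's conjecture by strengthening F\"uredi's inequality is due to Hu et al.~\cite{HLMNV}. Our contribution is a saving that does not decay with $r$.

\begin{theorem}\label{thm:stability}
Let $\varepsilon=3\cdot10^{-10}$. For every $r\ge2$ and every $K_{r+1}$-free graph $G$, we have $D_r(G)\le(1-\varepsilon)\,t(G)$.
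\end{theorem}

\noindent\textbf{Outline.} Section~\ref{sec:constructions} contains the constructions. Theorem~\ref{thm:rainbow} is proved in Section~\ref{sec:rainbow}, and Theorems~\ref{thm:cut} and~\ref{thm:stability} in Section~\ref{sec:cut}; these two sections are independent of each other. Section~\ref{sec:remarks} describes the cases that we leave open.

\section{Constructive lower bounds}\label{sec:constructions}

For rainbow triangles the parts of a blow-up must themselves be colored well. We therefore iterate, as Pippenger and Golumbic~\cite{PG} did for induced subgraphs.

\begin{definition}
Let $C$ be an edge-colored complete graph on $n\ge2$ vertices. Its \emph{$j$-fold iterated blow-up} $C^j$ has vertex set $V(C)^j$. The color of $xy$ is the color of $x_iy_i$ in $C$, where $i$ is the first coordinate in which $x$ and $y$ differ.
\end{definition}

\begin{lemma}\label{lem:blowup}
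If $C$ has $R$ rainbow triangles, then $C^j$ has $R\,(n^{3j}-n^j)/(n^3-n)$ of them. Consequently, $6F_q(n)\le\rho_q(n^3-n)$ for every $n$.
\end{lemma}

\begin{proof}
Split $C^j$ into $n$ copies of $C^{j-1}$ by the first coordinate. A triangle with exactly two vertices in one copy is not rainbow. The count $R_j$ thus satisfies $R_j=Rn^{3(j-1)}+nR_{j-1}$, which gives the formula. For the second claim take $C$ extremal and let $j\to\infty$.
\end{proof}

\paragraph{Construction in Theorem~\ref{thm:rainbow}.}
Let $m=q-1$. A Cayley coloring of a group is given by a partition of its non-identity elements into symmetric sets, one per color. Pairs of incident edges of equal color cannot be avoided, but they spoil the fewest triangles when they close up to monochromatic ones. This happens when each set is a subgroup with the identity removed, as for the $q$ one-dimensional subspaces of $\FF_m^2$.

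More generally, given any affine plane of order $m$, color each pair of points by the parallel class of its line. This coloring is familiar from Gy\'arf\'as' work on monochromatic components~\cite{Gyarfas}, and for $m=2$ it is the coloring of Erd\H{o}s and S\'os. A triangle is rainbow exactly when it is not collinear, so
\begin{equation}\label{eq:plane}
6R=m^2(m^2-1)(m^2-m)=\rho_q^*\,(m^6-m^2).
\end{equation}
By Lemma~\ref{lem:blowup}, the iterated blow-up on $N=m^{2j}$ vertices has $\rho_q^*(N^3-N)/6$ rainbow triangles. Recall that affine and projective planes exist for the same orders.

\paragraph{Constructions in Theorems~\ref{thm:cut} and~\ref{thm:stability}.}
In a blow-up of $K_r$, some optimal bipartition splits no part, because the vertices of a part are non-adjacent and have the same neighbors. If all parts have size $n/r$, then $D_2$ equals $(n/r)^2$ times
\[
\binom{\lfloor r/2\rfloor}{2}+\binom{\lceil r/2\rceil}{2}=\left\lfloor\frac{(r-1)^2}{4}\right\rfloor .
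\]

The factor in Theorem~\ref{thm:stability} cannot be less than $4/5$. For even $r$, let $G$ be the complement of $r/2$ disjoint pentagons, a Cayley graph of $\ZZ_5\times\ZZ_{r/2}$. It is $K_{r+1}$-free and has $t(G)=5r/8$. Any $k$ vertices span at least $k-2$ edges, so $D_r(G)\ge 5r/2-2r=\frac45t(G)$.

\section{Upper bounds for rainbow triangles through a sum of squares}\label{sec:rainbow}

Throughout this section let $q\ge17$ and
\[
m=q-1,\qquad p=m^{-2}\le\tfrac1{256},\qquad \kappa=m/q,\qquad \rho=\rho_q,\qquad \rho^*=\rho_q^*.
\]
We will use the identities
\begin{equation}\label{eq:identities}
p\,m(m-1)=\kappa(1-p)\qquad\text{and}\qquad\kappa(1-p)^2=(1-p^2)\rho^*.
\end{equation}
We assume that $\rho\ge\rho^*$. Our aim is to show that $\rho=\rho^*$ and that a plane of order $m$ exists.

Let $\chi$ be a coloring with $F_q(n)$ rainbow triangles on a set $V$ of $n$ vertices, where $n$ is large. Give each loop $vv$ an arbitrary color. A triple with a repeated vertex is then never rainbow. We write $|\cdot|$ for the uniform probability measure on $V$, $V^2$, or $V^3$, and $\EE$ for the average over a vertex. The measure $T$ of the set of rainbow triples is $\rho-o(1)$. By Lemma~\ref{lem:blowup}, the rainbow triples inside any $S\subseteq V$ have measure at most $\rho|S|^3$.

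\subsection{Close and far pairs}

We first need a substitute for lying in the same part of a blow-up.

\begin{definition}
The \emph{agreement} of $v$ and $w$ is $a(v,w)=|\{z:\chi(vz)=\chi(wz)\}|$. The two vertices are \emph{close} if $a(v,w)\ge3/4$ and \emph{far} otherwise. Let $S(v)$ be the set of vertices close to $v$, which contains $v$, and put
\[
s(v)=|S(v)|,\qquad \ell(v)=1-s(v),\qquad \sigma(v)=s(v)-p.
\]
\end{definition}

Let $d_c(v)$ be the measure of the vertices joined to $v$ in color $c$, and let $\ell_c(v)$ be the measure of those among them that are far from $v$.

\begin{lemma}\label{lem:apriori}
For every vertex $v$ and color $c$, we have $d_c(v)\le1/7$ and $s(v)\le2p$.
\end{lemma}

\begin{proof}
The numbers of rainbow triangles through two vertices differ by at most $n$, since otherwise replacing one by a copy of the other would increase the total. Hence the pairs $(w,z)$ that do not form a rainbow triple with $v$ have measure at most $1-\rho^*+o(1)$. This measure equals $\sum_cd_c(v)^2+2I(v)$, where
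\[
I(v)=|\{(w,z):\chi(vz)=\chi(wz)\ne\chi(vw)\}|.
\]
Since $1-\rho^*-\frac1q=\frac{2m}{q(m^2+1)}<\frac2{qm}$, for large $n$ we obtain
\[
\sum_c\Big(d_c(v)-\frac1q\Big)^2+2I(v)\le\frac2{qm}.
\]
The $q$ deviations sum to zero, so each square is at most $m/q$ times the sum of all squares. Thus $d_c(v)\le(1+\sqrt2)/q<1/7$. It follows that $I(v)\ge(3/4-1/7)s(v)\ge s(v)/2$, and so $s(v)\le2/(qm)\le2p$.
\end{proof}

Let $f(v)$ be the measure of the pairs $(y,z)$ such that $(v,y,z)$ is rainbow and pairwise far, and put $\eta(v)=\kappa\ell(v)^2-f(v)$. We also track three kinds of triples that are absent from our construction:
\begin{align*}
J(v)&=|\{(w,z): w,z\notin S(v),\ \chi(vz)=\chi(wz)\ne\chi(vw)\}|,\\
X(v)&=|\{(w,z): w\in S(v),\ z\notin S(v),\ \chi(vz)\ne\chi(wz)\}|,\\
\Lambda&=|\{(u,v,w): v,w\in S(u),\ w\notin S(v)\}|.
\end{align*}
We omit the argument $v$ when it is clear. The pairs of vertices that are far from $v$ and joined to it in different colors have measure $\ell^2-\sum_c\ell_c^2=\kappa\ell^2-\sum_c(\ell_c-\ell/q)^2$. They include three disjoint sets: the pairs counted by $f$, those counted by $J$, and the reverses of the latter. Therefore
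\begin{equation}\label{eq:eta}
\eta\ge2J+\sum_c(\ell_c-\ell/q)^2 .
\end{equation}

\begin{lemma}\label{lem:count}
We have $\Lambda\le3p\,\EE\eta$ and
\[
T\le\EE\big[\kappa\ell^2+\rho s^2+3X-(1-9p)\eta\big].
\]
\end{lemma}

\begin{proof}
Suppose that $v$ and $w$ are far, but both are close to some $u$. Then $a(v,w)\ge1/2$. By Lemma~\ref{lem:apriori}, the vertices $z$ for which $(w,z)$ is counted by $J(v)$ have measure at least $1/2-1/7-2p>1/3$. The possible $u$ have measure at most $2p$. Hence $\Lambda\le6p\,\EE J\le3p\,\EE\eta$.

The pairwise far rainbow triples have measure $\EE[\kappa\ell^2-\eta]$. If a rainbow triangle has both a close and a far pair, then two of its six orderings $(v,w,z)$ are counted by $\EE X$. Such triples thus have measure at most $3\,\EE X$.

It remains to show that the pairwise close rainbow triples have measure at most $\rho\,\EE s^2+3\Lambda$. Give each triple the weight
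\[
\omega(x,y,z)=\EE_u\big[\mathbf 1_{\{x,y,z\in S(u)\}}/s(u)\big].
\]
The rainbow triples have total weight at most $\EE_u[\rho s(u)^3/s(u)]=\rho\,\EE s^2$. By convexity,
\[
\frac1{s(u)}\ge\frac1{s(x)}-\frac{s(u)-s(x)}{s(x)^2}\ge\frac1{s(x)}-\frac{|S(u)\setminus S(x)|}{s(x)^2}.
\]
Integrating over $u\in S(x)\cap S(y)\cap S(z)$ gives
\[
1-\omega(x,y,z)\le\frac{|S(x)\setminus S(y)|}{s(x)}+\frac{|S(x)\setminus S(z)|}{s(x)}
+\frac{\EE_u\big[\mathbf 1_{\{u\in S(x)\}}|S(u)\setminus S(x)|\big]}{s(x)^2}.
\]
Each term on the right is non-negative and integrates to exactly $\Lambda$ over the triples with $y,z\in S(x)$. This proves the claim and the lemma.
\end{proof}

\subsection{The certificate}

In an affine plane, a point off the line $yz$ is determined by its colors to $y$ and $z$. So a single labelled edge gives these points unique neighborhoods, in the terminology of~\cite{PPSS}, and in the blow-up each of these neighborhood classes has measure $p$. This tells us which squares to take.

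\begin{lemma}\label{lem:squares}
We have $\EE\big[\kappa\ell(\sigma-\sigma^2)-1.7\kappa X+(0.45+2p)\eta\big]\ge0$.
\end{lemma}

\begin{proof}
For a far pair $(y,z)$ and distinct colors $b,c\ne\chi(yz)$, define the \emph{cell}
\[
C_{bc}(y,z)=\{v\notin S(y)\cup S(z):\chi(vy)=b,\ \chi(vz)=c\}.
\]
Each far pair has $m(m-1)$ cells. Let $B(v,w)$ be the measure of the far pairs $(y,z)$ having a cell that contains both $v$ and $w$. We sum $(|C_{bc}(y,z)|-p)^2$ over $b,c$ and integrate over the far pairs to get
\begin{equation}\label{eq:sos}
0\le\EE_{v,w}B(v,w)-2p\,\EE f+p^2m(m-1)\,\EE\ell .
\end{equation}

Fix $v,w$ and let $Z=\{z\notin S(v):\chi(vz)=\chi(wz)\}$. Any pair counted by $B(v,w)$ consists of two members of $Z$ that are joined to $v$ in different colors.

If $w$ is close to $v$, then $|Z|=\ell-x$, where $x\le1/4$ is the measure of the $z$ for which $(w,z)$ is counted by $X(v)$. By the Cauchy--Schwarz inequality and since $\ell\ge1-2p$,
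\[
B(v,w)\le\kappa(\ell-x)^2\le\kappa\ell^2-1.7\kappa x.
\]
If $w$ is far from $v$, let $Z_0$ consist of the members of $Z$ joined to $v$ in color $\chi(vw)$. Then $j=|Z\setminus Z_0|$ is the measure of the $z$ for which $(w,z)$ is counted by $J(v)$, and
\[
B(v,w)\le|Z|^2-|Z_0|^2=j\,(|Z|+|Z_0|)\le j\,(3/4+1/7)\le0.9j.
\]
Averaging over $w$ and using~\eqref{eq:eta}, we find $\EE_wB(v,w)\le\kappa\ell^2s-1.7\kappa X+0.45\eta$.

Substitute this and $f=\kappa\ell^2-\eta$ into~\eqref{eq:sos}. By~\eqref{eq:identities}, the terms that involve neither $X$ nor $\eta$ add up to
\[
\kappa\ell\big(\ell(s-2p)+p(1-p)\big)=\kappa\ell\big((1-p-\sigma)(\sigma-p)+p(1-p)\big)=\kappa\ell(\sigma-\sigma^2).\qedhere
\]
\end{proof}

\subsection{Establishing the bound and reconstructing the plane}

\begin{proof}[Proof of Theorem~\ref{thm:rainbow}]
Define $\lambda$ by $\lambda\kappa=2\kappa-2\rho p/(1-p)$. Then $\lambda\le2$ and $\lambda\kappa\ge\frac{32}{17}-\frac2{255}>1.87$. Add $\lambda$ times the inequality of Lemma~\ref{lem:squares} to that of Lemma~\ref{lem:count}. The coefficient of $X$ becomes $3-1.7\lambda\kappa<-1/6$, and that of $\eta$ is at most $-0.1+13p<-1/25$. Our choice of $\lambda$ cancels the terms linear in $\sigma$, and we have
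\[
\kappa\ell^2+\rho s^2+\lambda\kappa\ell(\sigma-\sigma^2)=\kappa(1-p)^2+\rho p^2+\big(\kappa+\rho-\lambda\kappa(1+\ell)\big)\sigma^2 .
\]
The coefficient of $\sigma^2$ is at most $2-1.87\cdot1.99<-1$. With~\eqref{eq:identities} we conclude that
\begin{equation}\label{eq:main}
T+\EE\Big[\sigma^2+\frac X6+\frac{\eta}{25}\Big]\le(1-p^2)\rho^*+p^2\rho .
\end{equation}
As $n\to\infty$ we have $T\to\rho$, so $\rho\le\rho^*$. Thus $\rho_q\le\rho_q^*$ for every $q\ge17$. The bound on $F_q(n)$ follows from Lemma~\ref{lem:blowup}, and its sharpness from~\eqref{eq:plane}.

It remains to construct a plane when $\rho=\rho^*$. In that case $\EE\sigma^2$, $\EE X$, and $\EE\eta$ tend to zero by~\eqref{eq:main}. By~\eqref{eq:eta} and Lemma~\ref{lem:count}, so do $\EE J$ and $\Lambda$. Moreover, for a random vertex we have $s\to p$ and $\ell_c\to(1-p)/q=(m-1)p$ in probability.

Choose $\delta>0$ small in terms of $m$, then $N$ large, and then $n$ large. Sample $N$ vertices independently, treating repeated vertices as different members of the sample. By Hoeffding's inequality and a union bound, the following hold with positive probability.
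\begin{itemize}\setlength\itemsep{0em}
\item[(i)] No three members form a triple counted by $\Lambda$, $\EE X$, or $\EE J$.
\item[(ii)] Every member is close to $(p\pm\delta)N$ members, and is joined in each color to $((m-1)p\pm\delta)N$ members far from it.
\end{itemize}
By (i), closeness is an equivalence relation on the sample, all pairs between two classes have the same color, and no three classes span exactly two colors. By (ii), there are exactly $m^2$ classes, each joined to exactly $m-1$ others in every color. Each color therefore partitions the classes into cliques of size $m$. These cliques form a $2$-$(m^2,m,1)$ design, that is, an affine plane of order $m$.
\end{proof}

\section{Stability that is uniform in the clique size}\label{sec:cut}

Let $G$ be a $K_{r+1}$-free graph on a set $V$ of $n$ vertices and put $\mu=n/r$. We may assume $\mu\ge1$, since otherwise $D_r(G)=0$. In this section $|\cdot|$ denotes cardinality, and all neighborhoods are taken in the \emph{complement} of $G$. Given $x\in A\subseteq V$, let $N[x]$ be the closed neighborhood of $x$ in $\overline G[A]$ and let $d(x)=|N[x]|$. The set $A$ will be clear from the context. Define
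\[
W(A)=\sum_{x\in A}d(x)\qquad\text{and}\qquad\tau(A)=W(A)-2\mu|A|+r\mu^2,
\]
so that $\tau(V)=2t(G)$. The \emph{cost} of a partition is twice the number of edges of $G$ inside its parts. We need a partition of $V$ into $r$ possibly empty parts of cost at most $(1-\varepsilon)\tau(V)$.

Starting from $A=V$, repeatedly delete a vertex with $d(x)>3\mu$, and let $U$ be the set that remains. Each deletion lowers $\tau$ by $2d(x)-1-2\mu\ge3\mu$. Returning a vertex to a smallest part raises the cost by at most $2\mu$. It therefore suffices to partition $U$ at cost at most $(1-\varepsilon)\tau(U)$.

\subsection{A random greedy partition}

We use F\"uredi's greedy partition~\cite{Furedi} with random pivots, as in the clustering algorithm of Ailon, Charikar, and Newman~\cite{ACN}. Give the vertices of $U$ independent exponential clocks of rate $1$. Let $A_s$ be the set of vertices alive at time $s$, where $A_0=U$. When the clock of a living vertex $v$ rings, $v$ \emph{fires}: its current neighborhood $N[v]$ is removed and becomes the \emph{part of $v$}. The vertices that fire form a clique in $G$, so there are at most $r$ parts. Degrees never increase, and hence never exceed $3\mu$.

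For a function $\Phi$ of the living set, write $\langle\Phi\rangle=\EE\int_0^\infty\Phi(A_s)\,ds$. Every living vertex fires at rate $1$. So for any function $\varphi$ of the firing vertex and the living set just before it fires,
\begin{equation}\label{eq:rate}
\EE\sum_{\text{firings}}\varphi(v,A)=\Big\langle\sum_{v\in A}\varphi(v,A)\Big\rangle .
\end{equation}
By the Markov property, this also holds from any stopping time onwards.

A \emph{cherry} is an ordered triple $(x,v,y)$ of living vertices with $x,y\in N[v]$ and $y\notin N[x]$. Let $\gamma(v)$ be the number of cherries with center $v$, and set
\[
g=\Big\langle\sum_{v}\gamma(v)\Big\rangle\qquad\text{and}\qquad Q=\Big\langle\sum_v(d(v)-\mu)^2\Big\rangle .
\]
By~\eqref{eq:rate}, $g$ is the expected cost of the partition.

\begin{lemma}\label{lem:greedy}
We have $g+Q\le\tau(U)$.
\end{lemma}

\begin{proof}
When $v$ fires, $W$ falls by $2\sum_{x\in N[v]}d(x)-d(v)^2+\gamma(v)$. Summed over the living $v$, this is $\sum_v(d(v)^2+\gamma(v))$. Hence~\eqref{eq:rate} gives $W(U)=\langle\sum_vd(v)^2\rangle+g$. Likewise $|U|=\langle\sum_vd(v)\rangle$ and $r\ge\langle\sum_v1\rangle$. Insert these three relations into the definition of $\tau(U)$.
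\end{proof}

\subsection{Improving the partition}

We now show that if $Q$ is much smaller than $g$, then many vertices can be moved to a better part. Let $\theta=10^{-3}$. The following notions refer to the current living set.

\begin{definition}
A living vertex $x$ is \emph{normal} if $|d(x)-\mu|\le\theta\mu$, and \emph{low} if $d(x)<(1-\theta)\mu$. A \emph{twin} of $x$ is a vertex $y\in N[x]$ with $|N[y]\setminus N[x]|\le\mu/10$. A normal vertex $x$ is \emph{stable} if all but at most $\mu/4$ members of $N[x]$ are twins of $x$, and \emph{unstable} otherwise. A pair $(x,v)$ of normal vertices is \emph{weak} if $x\in N[v]$ and $|N[x]\cap N[v]|\le0.51\mu$.
\end{definition}

For a weak pair, both $N[x]\setminus N[v]$ and $N[v]\setminus N[x]$ have size at least $0.48\mu$. Suppose that $v$ fires at a moment when $(x,v)$ is weak and $x$ is stable. We then call $x$ a \emph{stray}, and let $Y_x$ be the set of its twins outside $N[v]$ at that moment. If some member of $Y_x$ fires later, we \emph{move} $x$ to the part of the first such member. All moves are carried out after the process has ended. Let $M$ be the expected number of moved vertices.

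\begin{lemma}\label{lem:move}
The expected cost after the moves is at most $g-\mu M/4$.
\end{lemma}

\begin{proof}
Every moved vertex has at least $0.48\mu$ neighbors in $G$ within its old part. Taking all moved vertices out thus lowers the cost by at least $0.48\mu$ for each of them.

Now consider an edge $xz$ of $G$ in the new part of $y$ that has a moved endpoint. We may name its endpoints so that $x$ was moved and was removed no later than $z$. Just before the removal of $x$, the vertex $z$ was alive and belonged to $N[y]\setminus N[x]$. As $y$ was then a twin of $x$, there are at most $\mu/10$ such $z$. Inserting the moved vertices therefore costs at most $0.2\mu$ for each of them.
\end{proof}

Let $L$ be the expected number of vertices that are low at some time. A low vertex stays low until it is removed, which happens at rate less than $\mu$. Its expected contribution to $Q$ is thus at least $(\theta\mu)^2/\mu$, and so
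\begin{equation}\label{eq:low}
\mu L\le10^6Q .
\end{equation}

\begin{lemma}\label{lem:weak}
We have $\langle\text{number of weak pairs}\rangle\le1000L+5M$.
\end{lemma}

\begin{proof}
By~\eqref{eq:rate}, the left side is the expected number of vertices $x$ removed by the firing of some $v$ with $(x,v)$ weak. Such an $x$ is a stray or is unstable at that moment.

Suppose that $x$ has just become a stray. Then $|Y_x|\ge0.48\mu-\mu/4=0.23\mu$. For $y\in Y_x$, the set $Y_x\cup N[y]$ lies in the former $N[x]\cup N[y]$, so it has size at most $1.101\mu$. If the clock of $y$ is the first in this set to ring, then $y$ fires. These events are disjoint for different $y$. Hence $x$ is moved with conditional probability at least $0.23/1.101>1/5$, and the expected number of strays is at most $5M$.

Next, fix $x$ and condition on the process up to the first time that $x$ is unstable. At that time at least $(\mu/4)(\mu/10)$ cherries start at $x$. Each cherry $(x,v,y)$ is destroyed at rate at most $d(x)+d(v)+d(y)\le8\mu$, so it survives for expected time at least $1/(8\mu)$.

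Let $\Delta$ be the total amount by which $d(x)$ falls from then on while $x$ stays alive. The firing of $y\notin N[x]$ lowers $d(x)$ by $|N[x]\cap N[y]|$, and the sum of these amounts over $y$ is the number of cherries starting at $x$. By~\eqref{eq:rate},
\[
\EE\Delta\ge\frac{\mu^2}{40}\cdot\frac1{8\mu}=\frac\mu{320}.
\]
On the other hand, $\Delta\le2\theta\mu$ unless $x$ becomes low, and $\Delta\le(1+\theta)\mu$ always. So $x$ becomes low with conditional probability at least $1/320-2\theta>10^{-3}$. The expected number of vertices that are ever unstable is therefore at most $1000L$.
\end{proof}

\begin{lemma}\label{lem:cherries}
We have $g\le3.1\cdot10^9\,(Q+\mu M/4)$.
\end{lemma}

\begin{proof}
We divide the cherries $(x,v,y)$ present at a given time into three classes.

First take those containing a vertex that is not normal. Such a vertex lies in at most $3(3\mu)^2$ cherries and has $(d-\mu)^2>\theta^2\mu^2$. This class contributes at most $27\cdot10^6Q$ to $g$.

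Next take the remaining cherries with $|N[x]\cap N[y]|>2\theta\mu$. Here the firing of $y$ would turn $x$ from normal to low, which happens at most once to each vertex. By~\eqref{eq:rate}, the expected time integral of the number of such pairs $(x,y)$ is at most $L$. Each pair has at most $2\mu$ centers, so this class contributes at most $2\mu L$.

Every other cherry satisfies
\[
|N[x]\cap N[v]|+|N[y]\cap N[v]|\le d(v)+|N[x]\cap N[y]|\le(1+3\theta)\mu,
\]
so $(x,v)$ or $(y,v)$ is weak. A weak pair $(x,v)$ accounts for at most $2d(v)\le3\mu$ cherries. Lemma~\ref{lem:weak} and~\eqref{eq:low} now give
\[
g\le27\cdot10^6Q+2\mu L+3\mu(1000L+5M)\le3029\cdot10^6Q+15\mu M.\qedhere
\]
\end{proof}

\subsection{From stability to maximum cuts}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Let $g'$ be the expected cost after the moves. By Lemmas~\ref{lem:greedy}, \ref{lem:move}, and~\ref{lem:cherries}, and since $g'\le g$,
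\[
g'\le\tau(U)-\Big(Q+\frac{\mu M}{4}\Big)\le\tau(U)-\frac{g'}{3.1\cdot10^9}.
\]
Hence $g'\le(1-\varepsilon)\tau(U)$, and some outcome has at most this cost.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Take a partition into $r$ parts with $i\le(1-\varepsilon)t(G)$ edges inside the parts. Put $\lfloor r/2\rfloor$ randomly chosen parts on one side and the rest on the other. Two given parts land on the same side with probability $\pi=\lfloor(r-1)^2/4\rfloor/\binom r2$. The ratio $\pi/(1-\pi)$ is $(r-2)/r$ for even $r$ and $(r-1)/(r+1)$ for odd $r$, so it is at least $1-2/r$. Thus
\begin{align*}
D_2(G)\le i+\pi\,(e(G)-i)&=\pi\,\frac{r-1}{2r}\,n^2-\pi\,t(G)+(1-\pi)\,i\\
&\le\left\lfloor\frac{(r-1)^2}{4}\right\rfloor\frac{n^2}{r^2}-(1-\pi)\Big(\varepsilon-\frac2r\Big)t(G).
\end{align*}
For $r\ge10^{10}$ we have $\varepsilon>2/r$, which proves the bound. Equality forces $t(G)=0$, and then $G$ is complete $r$-partite with equal parts by Tur\'an's theorem. The converse was shown in Section~\ref{sec:constructions}.
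\end{proof}

\section{Remarks and open problems}\label{sec:remarks}

\subsection{Few colors and missing planes}

Theorem~\ref{thm:rainbow} leaves out $4\le q\le16$. We expect it to hold for every $q\ge3$, which would give $\rho_4=3/5$ and $\rho_5=12/17$. For small $q$ the degree bound of Lemma~\ref{lem:apriori} is too weak to control the far pairs in Lemma~\ref{lem:squares}. When no plane of order $q-1$ exists, we have no candidate for the value of $\rho_q$. A heuristic search among Cayley colorings, as in~\cite{PPSS}, seems a natural way to find one, with $q=7$ as the first test.

\subsection{Small cliques}

We have not proved Sudakov's conjecture for any $r<10^{10}$. The constant $\varepsilon$ was not optimized, but a better constant alone cannot reach all $r$, because of the pentagons in Section~\ref{sec:constructions}. It is natural to ask whether that example is the worst one, that is, whether $D_r(G)\le\frac45t(G)$ always holds; compare~\cite{HLMNV}. By the proof of Theorem~\ref{thm:cut}, a positive answer would give the conjectured bound for all $r\ge9$.

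\begin{thebibliography}{99}\small\setlength\itemsep{0em}

\bibitem{ACN} N.~Ailon, M.~Charikar, and A.~Newman. Aggregating inconsistent information: ranking and clustering. \emph{J. ACM} 55, 2008.

\bibitem{BCLLP} J.~Balogh, F.~C.~Clemen, M.~Lavrov, B.~Lidick\'y, and F.~Pfender. Making $K_{r+1}$-free graphs $r$-partite. \emph{Combin. Probab. Comput.} 30, 2021.

\bibitem{BHLPVY} J.~Balogh, P.~Hu, B.~Lidick\'y, F.~Pfender, J.~Volec, and M.~Young. Rainbow triangles in three-colored graphs. \emph{J. Combin. Theory Ser. B} 126, 2017.

\bibitem{Bates} B.~Bates, Z.~Berikkyzy, N.~Chiem, G.~Elvin, R.~Fines, M.~Lie, H.~Mikul\'as, I.~Reiter, and K.~Zhou. Bounds for rainbow-uncommon graphs. arXiv:2403.04055, 2024.

\bibitem{DeSilva} J.~De Silva, X.~Si, M.~Tait, Y.~Tun\c{c}bilek, R.~Yang, and M.~Young. Anti-Ramsey multiplicities. \emph{Australas. J. Combin.} 73, 2019.

\bibitem{EH} P.~Erd\H{o}s and A.~Hajnal. On Ramsey like theorems. Problems and results. In \emph{Combinatorics (Proc. Conf. Combinatorial Math., Oxford)}, 1972.

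\bibitem{EF} C.~Even-Zohar and N.~Feinstein. Improved constructions for Ramsey multiplicities. arXiv:2612.16697, 2026.

\bibitem{Furedi} Z.~F\"uredi. A proof of the stability of extremal graphs, Simonovits' stability from Szemer\'edi's regularity. \emph{J. Combin. Theory Ser. B} 115, 2015.

\bibitem{Gyarfas} A.~Gy\'arf\'as. Partition coverings and blocking sets in hypergraphs (in Hungarian). \emph{Commun. Comput. Autom. Inst. Hungar. Acad. Sci.} 71, 1977.

\bibitem{HLMNV} P.~Hu, B.~Lidick\'y, T.~Martins, S.~Norin, and J.~Volec. Large multipartite subgraphs in $H$-free graphs. In \emph{Extended Abstracts EuroComb 2021}. Birkh\"auser, 2021.

\bibitem{KRS} D.~Kor\'andi, A.~Roberts, and A.~Scott. Exact stability for Tur\'an's theorem. \emph{Adv. Comb.}, 2021.

\bibitem{PPSS} O.~Parczyk, S.~Pokutta, C.~Spiegel, and T.~Szab\'o. New Ramsey multiplicity bounds and search heuristics. arXiv:2206.04036, 2022.

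\bibitem{PST} O.~Pikhurko, J.~Slia\v{c}an, and K.~Tyros. Strong forms of stability from flag algebra calculations. \emph{J. Combin. Theory Ser. B} 135, 2019.

\bibitem{PG} N.~Pippenger and M.~C.~Golumbic. The inducibility of graphs. \emph{J. Combin. Theory Ser. B} 19, 1975.

\bibitem{Razborov} A.~A.~Razborov. Flag algebras. \emph{J. Symbolic Logic} 72, 2007.

\bibitem{Sudakov} B.~Sudakov. Making a $K_4$-free graph bipartite. \emph{Combinatorica} 27, 2007.

\end{thebibliography}

\end{document}
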